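\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Lace}{{\tt Lace}}
\newcommand{\Bends}{{\tt Bends}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Sc}{Scat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\bdim}{\mathbf{dim}}

\begin{document}
\pagestyle{plain}
\title{Durfee identities for all quivers and a positive formula for
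quantum cluster monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend M.~Reineke's partition identity from Dynkin quivers to all
quivers and all slope functions. This expresses the Poincar\'e series of
every stack of semistable quiver representations as a sum without signs. We
deduce it from a recursive description of every wall of a skew-symmetric
quantum cluster scattering diagram, in terms of objects we call nested laces.
The description also gives a cancellation-free formula for the quantum theta
functions, and hence the quantum cluster monomials, of every skew-symmetric
quantum cluster algebra. The proof is elementary. A trace map for periodic
quivers reduces each wall crossing to the Durfee rectangle identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that the wall crossing formulas of an arbitrary quiver can be
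assembled, without cancellation, from the Durfee rectangle identity
\begin{equation}\label{eqn:durfee}
\frac1{(q)_a(q)_b}=\sum_{k}\frac{q^{(a-k)(b-k)}}{(q)_{a-k}(q)_k(q)_{b-k}},
\qquad (q)_k=(1-q)\cdots(1-q^k).
\end{equation}

\subsection{Partition identities and semistable representations}
Let $Q$ be a finite quiver with vertex set $I$. Loops and oriented cycles are
allowed. For $d,e\in\N^I$ put $|d|=\sum_i d_i$ and
\[\chi(d,e)=\sum_i d_ie_i-\sum_{i\to j}d_ie_j.\]
When $Q$ is Dynkin, M.~Reineke's identity \cite{Rei10,Kel} reads
\begin{equation}\label{eqn:reineke}
\prod_{i}\frac1{(q)_{d_i}}=\sum_\eta q^{\operatorname{codim}\eta}
\prod_\beta\frac1{(q)_{\eta_\beta}}.
\end{equation}
Here $\eta$ runs over the ways to write $d=\sum_\beta\eta_\beta\beta$ as a sum
of positive roots. The codimension of the corresponding orbit is a quadratic
form in $\eta$. In type $A$ the roots are the strands of a lacing diagram.
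R.~Rim\'anyi--A.~Weigandt--A.~Yong \cite{RWY} proved (\ref{eqn:reineke}) in
that case by cutting multipartitions along Durfee rectangles. They proposed
this as a first step toward the combinatorics of more advanced dilogarithm
identities.

For general $Q$, orbits are replaced by Harder--Narasimhan strata. Fix an
additive map $\Theta:\Z^I\to\R$ and define the {\bf slope}
$\mu(d)=\Theta(d)/|d|$. Let
\[P^\mu_d(q)=\sum_k q^k\dim H^{2k}_{{\sf GL}(d)}
\bigl({\sf Rep}^{\mu\text{-ss}}_Q(d);\Q\bigr)\]
be the Poincar\'e series of the stack of semistable representations. These
series are determined by the Harder--Narasimhan recursion \cite{Kir,Rei03}
\begin{equation}\label{eqn:HN}
\prod_i\frac1{(q)_{d_i}}=\sum q^{-\sum_{k<l}\chi(d^k,d^l)}
P^\mu_{d^1}\cdots P^\mu_{d^p}.
\end{equation}
The sum is over $d=d^1+\cdots+d^p$ with $d^k\neq0$ and
$\mu(d^1)>\cdots>\mu(d^p)$. Solving (\ref{eqn:HN}) directly gives an
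alternating sum. We solve it in the form (\ref{eqn:reineke}).

\begin{theorem}[Durfee identity for all quivers]\label{thm:durfee}
Given $Q$, $\mu$ and $n\geq1$, the construction of Sections~\ref{sec:lace}
and~\ref{sec:durfee} produces a finite set $\mathcal S$ of strands, nonzero
vectors $\bdim s\in\N^I$ for $s\in\mathcal S$, and a homogeneous integral
quadratic form $r$ on $\Z^{\mathcal S}$ with the following property. For
$0<|d|\leq n$,
\begin{equation}\label{eqn:main}
\prod_i\frac1{(q)_{d_i}}=\sum_\eta q^{r(\eta)}
\prod_{s\in\mathcal S}\frac1{(q)_{\eta_s}},
\end{equation}
where $\eta\in\N^{\mathcal S}$ runs over the solutions of
$\sum_s\eta_s\bdim s=d$. The terms that use only strands of slope $\mu(d)$
add up to $P^\mu_d(q)$.
\end{theorem}

We do not assume that $d$ is indivisible or that $\mu$ is generic.

\begin{example}\label{exa:K2}
Let $Q$ be $1\rightrightarrows2$, with $\mu(e_1)>\mu(e_2)$. The strands of
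slope $\mu(1,1)$ are $s_0$, of dimension $(1,1)$, and $s_j$, of dimension
$(j,j)$, for $j\geq1$. The theorem gives
\[P^\mu_{(k,k)}=\sum_{\eta_0+\eta_1+2\eta_2+\cdots=k}
\frac{q^{\sum_{i,j\geq1}\min(i,j)\eta_i\eta_j}}
{(q)_{\eta_0}(q)_{\eta_1}(q)_{\eta_2}\cdots}.\]
The strand $s_0$ accounts for the modules supported on
$\mathbb A^1\subset\mathbb P^1$. The others account for the Jordan blocks at
infinity. \qed
\end{example}

\subsection{Walls and nested laces}\label{sec:defs}
Put $q=v^2$. Let $I$ be any set, and let $\langle\,,\rangle$ be an integral
skew-symmetric form on the group $\Z^I$ of finitely supported vectors. We work
with formal sums $\sum_{\gamma\in\N^I}a_\gamma x^\gamma$ over $\Q(v)$, where
\[x^\alpha x^\beta=v^{\langle\alpha,\beta\rangle}x^{\alpha+\beta},\qquad
x_i=x^{e_i}.\]
Write $f\equiv_n f'$ if the coefficients agree whenever $|\gamma|\leq n$. The
{\bf quantum dilogarithm} is $\E(x)=\sum_k v^{k^2}x^k/(q)_k$. Comparing
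coefficients shows that (\ref{eqn:durfee}) is the pentagon identity
\begin{equation}\label{eqn:pentagon}
\E(x_2)\E(x_1)=\E(x_1)\E(x^{e_1+e_2})\E(x_2)\qquad
\text{when }\langle e_1,e_2\rangle=1.
\end{equation}

Let $\theta:\Z^I\to\R$ be additive. A series $g$ with constant term $1$
factors uniquely as $g=g_+g_0g_-$, where $g_+-1$, $g_0-1$ and $g_--1$ are
supported on nonzero vectors with $\theta>0$, $\theta=0$ and $\theta<0$
respectively. The {\bf wall} of $g$ at $\theta$ is $W_\theta(g)=\log g_0$. For
primitive $\gamma\in\N^I$, let $W^\gamma_\theta(g)$ be its part supported on
multiples of $\gamma$. Call $\theta$ {\bf generic for $\gamma$} if its kernel
on $\Z^{\supp\gamma}$ is $\Z\gamma$.

Put $\theta_\gamma=\langle\gamma,\cdot\rangle$. The {\bf incoming part} of $g$
is
\[\In(g)=\sum_{\gamma\neq0}
\bigl([x^\gamma]W_{\theta_\gamma}(g)\bigr)\,x^\gamma.\]
Its coefficient at $\gamma$ is $[x^\gamma]g$ plus a function of the
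coefficients of $g$ at vectors $\beta<\gamma$ (in the componentwise order). So
$\In$ is a bijection onto the series with constant term $0$. Let $\Sc$ be the
inverse. This is M.~Kontsevich--Y.~Soibelman's description of a consistent
scattering diagram by its initial data \cite{KS}; see also
\cite[\S1.2]{GHKK}. The {\bf quantum cluster scattering diagram} consists of
the walls of $\Sc\bigl(\sum_i\log\E(x_i)\bigr)$.

Now let $I$ be finite, and let $\sigma$ be the shift $(i,h)\mapsto(i,h+1)$ of
$I\times\Z$. A skew-symmetric form on $\Z^{I\times\Z}$ is {\bf periodic} if it
is $\sigma$-invariant and each basis vector pairs nontrivially with only
finitely many others. Write $\gamma\mapsto\bar\gamma$ for the projection to
$\Z^I$. Define the {\bf quotient form} and the {\bf index} by
\[\langle\bar\alpha,\bar\beta\rangle
=\sum_{w\in\Z}\langle\alpha,\sigma^w\beta\rangle,
\qquad
\ind\gamma=\sum_{w>0}\langle\gamma,\sigma^w\gamma\rangle.\]
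Join two elements of $I\times\Z$ if they pair nontrivially, and call
$\gamma\ne0$ {\bf connected} if its support is. Up to $\sigma$, there are
finitely many connected $\gamma\in\N^{I\times\Z}$ in each degree. Let $\fp$ be
the Lie algebra of $\sigma$-invariant series supported on connected vectors.
The {\bf trace} on $\fp$ is
\[\tr\Bigl(\sum_\gamma a_\gamma x^\gamma\Bigr)
=\sum_{\gamma\bmod\sigma}a_\gamma v^{\ind\gamma}x^{\bar\gamma}.\]

A {\bf nested lace} $B$ (or just a lace) and its series $L_B(x)$ are defined
recursively.
\begin{itemize}
\item The symbol $\bullet$ is a lace, of depth $0$, and
$L_\bullet(x)=\log\E(x)$.
\item Take a finite set $I$ and a periodic form on $\Z^{I\times\Z}$ whose
quotient form is zero. For each $i\in I$ take a lace $B_i$ and an integer
$k_i\geq1$. These data form a lace $B$, whose depth is one more than the
largest depth of a $B_i$. Its series is
\[L_B(x)=\tr\log\Sc\Bigl(\sum_{i,h}L_{B_i}(x_{i,h})\Bigr)
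\Big|_{x_i=x^{k_i}}.\]
\end{itemize}
The {\bf empty lace} has $I=\emptyset$, depth $1$ and series $0$. If the
periodic form is zero, then $L_B(x)=\sum_iL_{B_i}(x^{k_i})$.

Thus a lace is a finite rooted tree decorated with integers. Its
{\bf strands} are the leaves marked $\bullet$. Follow the path from the root
to a strand $s$. The product of the numbers $k_i$ along it is the {\bf size}
of $s$, and the sum of the numbers $\ind e_{i,0}$ is $\ind s$. Induction on
depth gives
\begin{equation}\label{eqn:linear}
[x]L_B(x)=\frac v{1-q}\sum_{s\text{ of size }1}v^{\ind s}.
\end{equation}

Our main result is that laces are closed under scattering.

\begin{theorem}\label{thm:lace}
Let $I$ be a finite set, with any integral skew-symmetric form on $\Z^I$. Let
$B_i$ be laces and put $g=\Sc\bigl(\sum_iL_{B_i}(x_i)\bigr)$. Let $\theta$ be
generic for the primitive vector $\gamma\in\N^I$. For every $n$, the rules
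{\rm(R1)--(R4)} of Section~\ref{sec:rules} produce a lace
$B=\Lace_n(\gamma,\theta)$ with
\[W^\gamma_\theta(g)\equiv_nL_B(x^\gamma).\]
\end{theorem}

The rules list finite sets of lattice vectors and record their pairings. They
never compute a series or cancel one strand against another.

\begin{example}\label{exa:K3}
Take $\langle e_1,e_2\rangle=3$, $B_1=B_2=\bullet$, $\gamma=(2,3)$ and
$\theta=(3,-2)$. Rule (R3) passes to the periodic quiver with two arrows
$a_h\to b_h$ and one arrow $a_h\to b_{h+1}$. Up to shift, five lifts $\delta$
of $\gamma$ carry strands of size one.
\[\begin{array}{|l|r|l|}\hline
\delta&\ind\delta&\sum v^{\ind s}\text{ in the lace of }\delta\\\hline
2a_0+3b_0&6&1\\
a_0+a_1+b_0+2b_1&2&v^{-2}+2+v^2\\
2a_0+2b_0+b_1&0&v^{-2}+1+v^2\\
a_0+a_1+b_0+b_1+b_2&-2&v^{-2}+2+v^2\\
2a_0+b_0+2b_1&-6&1\\\hline
\end{array}\]
The thirteen strands give $v^{-6}(1+q+3q^2+3q^3+3q^4+q^5+q^6)$. This agrees
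with the known Betti numbers of this Kronecker moduli space. \qed
\end{example}

\subsection{Quantum cluster algebras}
Let $B$ be a lace and let $m,k\geq1$. Take $I=\{1,2\}$,
$\langle e_1,e_2\rangle=m$, $B_1=\bullet$ and $B_2=B$. Define $\Bends(B,m,k)$
to be the set of strands of size one in
$\Lace_{k+1}\bigl((1,k),\theta\bigr)$, where $\theta=(k,-1)$.

\begin{corollary}\label{cor:bend}
With $F=\exp L_B(x_2)$,
\[Fx_1F^{-1}=x_1+\sum_{k\geq1}\ \sum_{s\in\Bends(B,m,k)}
v^{\ind s}\,x^{(1,k)}.\]
If instead $\langle e_1,e_2\rangle=-m$, the same formula gives $F^{-1}x_1F$.
\end{corollary}

\begin{proof}
Write $Fx_1F^{-1}=\sum_ja_jx^{(1,j)}$ and $c=v/(1-q)$. By
Lemma~\ref{lem:product} below, $g=F\,\E(x_1)$. Modulo $x_1^2$ this equals
\[\Bigl(1+c\sum_{j<k}a_jx^{(1,j)}\Bigr)\cdot\bigl(1+ca_kx^{(1,k)}\bigr)\cdot
\Bigl(1+c\sum_{j>k}a_jx^{(1,j)}\Bigr)F,\]
which is the factorization at $\theta$. Hence
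$[x^{(1,k)}]W_\theta(g)=ca_k$. Now apply Theorem~\ref{thm:lace} and
(\ref{eqn:linear}). Negating the form reverses all products, which gives the
last statement.
\end{proof}

Consider a skew-symmetric quantum cluster algebra \cite{BZ}, in the setting of
B.~Davison--T.~Mandel \cite{DM}, and fix any seed. Its quantum torus has
normalized monomials $X^p$, and the $x_i$ are the monomials given by the
columns of the exchange matrix. A {\bf broken line} is a piecewise linear path
in the quantum cluster scattering diagram, with a monomial $cX^p$ on each
segment. The first segment has $c=1$. At a bend on a wall with function
$F=\exp W_\theta^\gamma$, the monomial $cX^p$ is replaced by the term of
exponent $p+k\gamma$ in $cF^{\epsilon}X^pF^{-\epsilon}$, for some $k\geq1$.
Here $\epsilon$ is the sign of $\langle p,\gamma\rangle$. A {\bf quantum theta
function} is the sum of the last monomials of the broken lines with a given
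initial exponent and generic endpoint. Every quantum cluster monomial is a
quantum theta function \cite[Theorem~1.1 and \S1.2]{DM}.

Fix an order $n$ in the $x_i$. Theorem~\ref{thm:lace} assigns a lace $B$ to
each wall on which a broken line bends. A {\bf laced broken line} is a broken
line together with a choice, at each bend, of a strand in
$\Bends(B,|\langle p,\gamma\rangle|,k)$. Its index is the sum of the indices
of these strands. Applying Corollary~\ref{cor:bend} at each bend gives the
following formula.

\begin{corollary}\label{cor:cluster}
To any order $n$, every quantum theta function of a skew-symmetric quantum
cluster algebra equals
\[\sum_{\ell}v^{\ind\ell}X^{p(\ell)}.\]
The sum is over the laced broken lines $\ell$ with the given initial exponent
and endpoint, and $p(\ell)$ is the last exponent. For large $n$ this gives the
full Laurent expansion of any quantum cluster monomial in any cluster.
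\end{corollary}

We now compare with earlier work. Nonnegativity of these coefficients is known.
It is due to Davison \cite{Dav} for cluster monomials and to Davison--Mandel
\cite{DM} for theta functions. Both proofs use cohomological
Donaldson--Thomas theory. What is new here is the counting rule, whose proof
needs no cohomology. Combinatorial formulas for quantum cluster variables
were known in special cases, such as rank two \cite{Rup} and unpunctured
surfaces \cite{Hua}. See also Q.~Tang's positivity theorem in rank three
\cite{Tan}.

At $v=1$, positivity was proved by K.~Lee--R.~Schiffler \cite{LS} and by
M.~Gross--P.~Hacking--S.~Keel--M.~Kontsevich \cite{GHKK}. The tight gradings
of A.~Burcroff--K.~Lee--L.~Mou \cite{BLM} give a closed positive formula for
classical walls in rank two. The proof in \cite{GHKK} reduces to two walls,
and then to the pentagon by a change of lattice. As \cite{DM} points out, in
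the quantum case one is left with two walls of arbitrary pairing. Rule (R3)
supplies the missing reduction.

Two of our tools have clear precedents. Rule (R4) follows the attractor flow,
as in \cite{KS} and in the flow tree formula of S.~Alexandrov--B.~Pioline
\cite{AP} and H.~Arg\"uz--P.~Bousseau \cite{AB}. That formula has signed
rational terms. The trace is a formal version of torus localization through
covering quivers, as studied by T.~Weist \cite{Wei}, M.~Boos--H.~Franzen
\cite{BF} and P.~Descombes \cite{Des}. Homomorphisms for finite Galois covers
appear in \cite{ACFM}. In other directions, \cite{BS} relates wild wall
crossing to symmetric quivers, and \cite{Rim} proves B.~Keller's
$A_2\square A_2$ identity by Durfee decompositions.

Our results have limits. The rules are recursive and involve choices of
generic perturbations, although the resulting series do not depend on them.
The proof of (\ref{eqn:main}) is not a bijection on multipartitions. For
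divisible $d$ we obtain the series $P^\mu_d$, but we do not obtain a positive
rule for the intersection Betti numbers of the coarse moduli space. Those
require a further plethystic logarithm \cite{MR}.

\section{Proof of Theorem~\ref{thm:lace}}\label{sec:lace}

\subsection{Walls}
The facts in this subsection are standard in the theory of scattering
diagrams. We prove them in the form we need.

The factors $g_+,g_0,g_-$ are found degree by degree from the
Baker--Campbell--Hausdorff formula. So their logarithms are Lie series in the
terms of $\log g$. In particular, if $g$ is supported on a submonoid of
$\N^I$, then so is $W_\theta(g)$. The coefficient of $x^\gamma$ in
$W_\theta(g)$, $\In(g)$ or $\Sc(f)$ depends only on the coefficients of the
argument at vectors $\beta\leq\gamma$. Thus these operations respect
$\equiv_n$. Also, when studying multiples of $\gamma$, we may set to zero all
variables outside $\supp\gamma$.

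\begin{lemma}\label{lem:basic}
\mbox{}
\begin{enumerate}
\item Suppose $\theta'(\beta)$ has the sign of $\theta(\beta)$ for all
$\beta\in\N^I$ with $|\beta|\leq n$ and $\theta(\beta)\neq0$. If $g_0$ is the
middle factor of $g$ at $\theta$, then
$W_{\theta'}(g)\equiv_nW_{\theta'}(g_0)$.
\item If $g$ is supported on $\ker\theta_\gamma$ and $\theta(\gamma)=0$, then
$W_\theta(g)$ and $\log g$ agree on multiples of $\gamma$.
\item Let $\pi:\Z^J\to\Z^I$ preserve the forms and map $\N^J$ to $\N^I$ with
finite fibers. Let $\pi_*$ be the algebra map $x^\beta\mapsto x^{\pi\beta}$.
Then $\pi_*W_{\theta\circ\pi}=W_\theta\pi_*$ and $\pi_*\Sc=\Sc\pi_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Factor $g_0$ at $\theta'$ and absorb $g_+$ and $g_-$ into the outer
factors.

(2) If $\alpha,\beta\in\ker\theta_\gamma$ and $\alpha+\beta$ is a multiple of
$\gamma$, then
$\langle\alpha,\beta\rangle=\langle\alpha,\alpha+\beta\rangle=0$. So no
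commutator contributes to $\log(g_+g_0g_-)$ on multiples of $\gamma$. Neither
does $\log g_\pm$.

(3) The first equality is uniqueness of the factorization. Since
$\theta_\beta=\theta_{\pi\beta}\circ\pi$, it implies $\pi_*\In=\In\pi_*$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $I=I_1\sqcup I_2$, with $\langle e_i,e_j\rangle\geq0$ for all $i\in I_1$
and $j\in I_2$. If $f_a$ involves only the variables of $I_a$, then
$\Sc(f_1+f_2)=\Sc(f_2)\Sc(f_1)$.
\end{lemma}

\begin{proof}
Put $g_a=\Sc(f_a)$ and $g=g_2g_1$. Then $\In(g)$ agrees with $f_a$ on
$\N^{I_a}$. Let $\gamma=\gamma_1+\gamma_2$ with $0\neq\gamma_a\in\N^{I_a}$, and
put $\theta=\theta_\gamma$. We must show that $[x^\gamma]W_\theta(g)=0$. We may
assume $I=\supp\gamma$.

If $\langle\gamma_1,\gamma_2\rangle=0$, the two sets of variables commute. Then
$W_\theta(g)=W_\theta(g_1)+W_\theta(g_2)$, which has no term $x^\gamma$.

Otherwise $\theta(\gamma_2)=\langle\gamma_1,\gamma_2\rangle>0$. The middle
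factor of $g$ is that of $(g_2)_0(g_2)_-(g_1)_+(g_1)_0$. This product is
supported on the monoid of vectors $\beta_1+\beta_2$ with
$\theta(\beta_2)\leq0$. Hence so is $W_\theta(g)$, and $\gamma$ is not in this
monoid.
\end{proof}

Fix $n$. Let $\delta\in\N^I$ be primitive with $\theta(\delta)=0$. A
{\bf refinement} $\theta^\delta$ is a functional on $\Z^{\supp\delta}$ that is
generic for $\delta$ and satisfies the following for all
$\beta\in\N^{\supp\delta}$ with $|\beta|\leq n$:
\begin{itemize}
\item if $\theta(\beta)\neq0$, then $\theta^\delta(\beta)$ has the sign of
$\theta(\beta)$;
\item if $\theta(\beta)=0\neq\langle\delta,\beta\rangle$, then
$\theta^\delta(\beta)$ has the sign of $\langle\delta,\beta\rangle$.
\end{itemize}
To obtain one, take $\theta+\varepsilon\theta_\delta$ for small
$\varepsilon>0$ and perturb it generically among the functionals that vanish on
$\delta$. Any choice may be used below.

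\begin{lemma}\label{lem:local}
The middle factor of $g$ at $\theta$ satisfies
\[g_0\equiv_n\Sc\Bigl(\sum_\delta W^\delta_{\theta^\delta}(g)\Bigr),\]
where $\delta$ runs over the primitive vectors in $\N^I$ with
$\theta(\delta)=0$ and $|\delta|\leq n$.
\end{lemma}

\begin{proof}
We compute $\In(g_0)$ on multiples of $\delta$, working on $\supp\delta$. Let
$g_{00}$ be the middle factor of $g_0$ at $\theta_\delta$. By definition,
$\In(g_0)$ and $\log g_{00}$ agree on these multiples. Two applications of
Lemma~\ref{lem:basic}(1) give
$W_{\theta^\delta}(g)\equiv_nW_{\theta^\delta}(g_{00})$. Now use
Lemma~\ref{lem:basic}(2).
\end{proof}

\subsection{The trace}
Fix a periodic form on $\Z^{I\times\Z}$ and give $\Z^I$ the quotient form,
which need not be zero. On series with finitely many terms in each degree,
define a linear map by
\[\Phi(x^\gamma)=v^{\ind\gamma}x^{\bar\gamma}.\]
Then $\Phi\sigma=\Phi$. If $a$ is supported on connected vectors, then
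$\tr\bigl(\sum_h\sigma^ha\bigr)=\Phi(a)$.

\begin{claim}\label{claim:twisted}
For finite sums of monomials $a$ and $b$,
\[\Phi(ba)=\Phi(a\cdot\sigma b),\qquad
\Phi(a\cdot\sigma^ub)=
\begin{cases}\Phi(a)\Phi(b)&\text{for }u\ll0,\\
\Phi(b)\Phi(a)&\text{for }u\gg0.\end{cases}\]
\end{claim}

\begin{proof}
Take $a=x^\alpha$ and $b=x^\beta$, and put
$c_w=\langle\alpha,\sigma^w\beta\rangle$. Expanding the index gives
\[\ind(\alpha+\sigma^u\beta)
=\ind\alpha+\ind\beta+\sum_{w>u}c_w-\sum_{w<u}c_w.\]
Put $C_u=\sum_{w\geq u}c_w-\sum_{w<u}c_w$ and
$z=v^{\ind\alpha+\ind\beta}x^{\bar\alpha+\bar\beta}$. Then
\[\Phi(a\cdot\sigma^ub)=v^{C_u}z,\qquad
\Phi(\sigma^ub\cdot a)=v^{C_{u+1}}z.\]
This proves the first formula. The second holds because $C_u$ equals
$\langle\bar\alpha,\bar\beta\rangle$ for $u\ll0$ and
$-\langle\bar\alpha,\bar\beta\rangle$ for $u\gg0$.
\end{proof}

\begin{proposition}\label{prop:trace}
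\mbox{}
\begin{enumerate}
\item The trace is a homomorphism of Lie algebras. Hence
$\Tr=\exp\circ\tr\circ\log$ is a group homomorphism on $\exp\fp$.
\item Let $g\in\exp\fp$ and let $\tilde\theta(\gamma)=\theta(\bar\gamma)$. Then
$W_{\tilde\theta}(g)\in\fp$ and $\tr W_{\tilde\theta}(g)=W_\theta(\Tr g)$.
\item If $f\in\fp$, then $\Sc(f)\in\exp\fp$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $a$ and $b$ be connected monomials. By Claim~\ref{claim:twisted},
\begin{align*}
\tr\Bigl[\sum_h\sigma^ha,\sum_h\sigma^hb\Bigr]
&=\sum_u\Phi\bigl([a,\sigma^ub]\bigr)\\
&=\sum_u\bigl(\Phi(a\cdot\sigma^ub)-\Phi(a\cdot\sigma^{u+1}b)\bigr)
=[\Phi(a),\Phi(b)].
\end{align*}

(2) The three factors of $g$ are $\sigma$-invariant by uniqueness. Their
logarithms are Lie series in connected monomials, so they lie in $\fp$. By
(1), $\Tr$ sends them to the three factors of $\Tr g$.

(3) The series $\Sc(f)$ is $\sigma$-invariant by Lemma~\ref{lem:basic}(3).
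Suppose $\supp\gamma$ splits into two nonempty parts that pair trivially.
Restrict to $\supp\gamma$. Then $f=f_1+f_2$ splits accordingly, and
Lemma~\ref{lem:product} writes $\Sc(f)$ as a product of two commuting series,
one for each part. So $\log\Sc(f)$ has no term $x^\gamma$.
\end{proof}

\subsection{The rules}\label{sec:rules}
We now define $\Lace_n(\gamma,\theta)$. First replace $I$ by $\supp\gamma$.
Then use the first rule that applies.

\smallskip
\noindent{\sf (R1) Initial cases.}
If $|\gamma|>n$, return the empty lace. If $\gamma=e_i$, return $B_i$.

\smallskip
\noindent{\sf (R2) The Durfee case.}
Suppose $I=\{1,2\}$, numbered so that $m=\langle e_1,e_2\rangle\geq0$. If $m=0$
or $\theta(e_1)<0$, return the empty lace. Otherwise, if $m=1$ and
$B_1=B_2=\bullet$, return $\bullet$ when $\gamma=(1,1)$, and the empty lace for
all other $\gamma$.

\smallskip
\noindent{\sf (R3) Unfolding.}
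This rule treats the remaining cases with $I=\{1,2\}$. If $B_a\neq\bullet$, let
$J_a$ be its top index set. It comes with a periodic form, integers $k_j$ and
laces $B_j'$. If $B_a=\bullet$, let $J_a$ have one element $j$, with zero form,
$k_j=1$ and $B'_j=\bullet$. Put $J=J_1\sqcup J_2$. Extend the two forms to
$\Z^{J\times\Z}$ by setting, for $i\in J_1$ and $j\in J_2$,
\[\langle e_{i,h},e_{j,h'}\rangle=
\begin{cases}
(m-1)\,[h'=h]+[h'=h+1]&\text{if }B_1=B_2=\bullet,\\
m\,k_ik_j\,[h'=h]&\text{otherwise.}
\end{cases}\]
A bracket is $1$ if its condition holds and $0$ if not. Place the lace $B'_j$
at each $(j,h)$. Define $p:\Z^J\to\Z^2$ by $p(e_j)=k_je_a$ for $j\in J_a$, and
put $\tilde\theta(\delta)=\theta(p\bar\delta)$.

Let $D$ be a set of representatives, modulo $\sigma$, of the primitive
connected $\delta\in\N^{J\times\Z}$ with $\tilde\theta(\delta)=0$ and
$|\delta|\leq n$. Return the lace with index set $D$ and with
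\[\langle e_{\delta,h},e_{\delta',h'}\rangle
=\langle\sigma^h\delta,\sigma^{h'}\delta'\rangle,\qquad
p\bar\delta=k_\delta\gamma,\qquad
B_\delta=\Lace_n(\delta,\tilde\theta^\delta).\]
The map $p$ preserves the quotient form. So the quotient form on $\Z^D$ is
$k_\delta k_{\delta'}\langle\gamma,\gamma\rangle=0$, as the definition of a
lace requires.

\smallskip
\noindent{\sf (R4) Flow.}
Suppose $|I|\geq3$. For $t\geq0$ put $\vartheta_t=\theta+t\theta_\gamma$. Let
$D_t$ be the set of primitive $\delta\in\N^I$ with $\vartheta_t(\delta)=0$ and
$|\delta|\leq n$. Call $t$ {\bf critical} if $D_t\neq\{\gamma\}$. Since
$\theta$ is generic, there are finitely many critical $t$, and $0$ is not one
of them. Genericity also gives
\begin{equation}\label{eqn:kernel}
\ker\vartheta_t\cap\ker\theta_\gamma=\Z\gamma\quad\text{in }\Z^I.
\end{equation}

For critical $t$, define $\pi:\Z^{D_t}\to\Z^I$ by $\pi(e_\delta)=\delta$, and
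pull back the form. Place the lace $\Lace_{n-1}(\delta,\vartheta_t^\delta)$ at
$\delta\in D_t$, and put $\zeta=-\theta_\gamma\circ\pi$. Let $\Gamma_t$ be the
set of primitive $\beta\in\N^{D_t}$, other than basis vectors, with
$\zeta(\beta)=0$ and $|\pi\beta|\leq n$. By (\ref{eqn:kernel}), each such
$\pi\beta$ is a multiple of $\gamma$. Return the lace with index set
$\bigsqcup_t\Gamma_t$, zero form, and
\[\pi\beta=k_\beta\gamma,\qquad B_\beta=\Lace_{n-1}(\beta,\zeta^\beta).\]

\begin{claim}\label{claim:terminates}
The recursion terminates.
\end{claim}

\begin{proof}
Each rule makes finitely many calls, and every call made by (R4) lowers $n$.
Consider a call made by (R3). The vector $\delta$ meets both $J_1\times\Z$ and
$J_2\times\Z$, because $p\bar\delta$ is a multiple of $\gamma$. If its support
has at least three elements, the call goes to (R4).

Suppose the support has two elements. If $B_1$ and $B_2$ are not both
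$\bullet$, the sum of the depths of the two laces drops. If both are
$\bullet$, then $m\geq2$, the new laces are again $\bullet$, and the new
pairing is $m-1$ or $1$. So the pair (sum of depths, pairing) drops
lexicographically. Hence any chain of calls stops, or reaches (R4), after
finitely many steps.
\end{proof}

We prove Theorem~\ref{thm:lace} by induction along the recursion. Rule (R1) is
clearly correct. When $I=\{1,2\}$, Lemma~\ref{lem:product} gives
\begin{equation}\label{eqn:two}
g=\exp L_{B_2}(x_2)\cdot\exp L_{B_1}(x_1).
\end{equation}
If $\theta(e_1)<0$, this is already of the form $g_+g_-$. If $m=0$, the factors
commute and can be put in that order. In both cases the wall is zero. The last
case of (R2) is (\ref{eqn:pentagon}). Two rules remain.

\begin{claim}\label{claim:unfold}
Rule {\rm(R3)} is correct if the calls that it makes are.
\end{claim}

\begin{proof}
Let $\tilde g=\Sc\bigl(\sum_{j,h}L_{B'_j}(x_{j,h})\bigr)$, and let $\tilde g_a$
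be the corresponding series for $J_a$. All pairings from $J_1\times\Z$ to
$J_2\times\Z$ are nonnegative. So $\tilde g=\tilde g_2\tilde g_1$ by
Lemma~\ref{lem:product}. The definition of $L_{B_a}$ says that
$p_*\Tr\tilde g_a=\exp L_{B_a}(x_a)$. Proposition~\ref{prop:trace} and
(\ref{eqn:two}) now give $p_*\Tr\tilde g=g$, and then
\begin{equation}\label{eqn:fold}
W_\theta(g)=p_*\tr\log\tilde g_0,
\end{equation}
where $\tilde g_0$ is the middle factor at $\tilde\theta$.

Apply Lemma~\ref{lem:local} to $\tilde g_0$. Disconnected $\delta$ contribute
nothing, since every wall of $\tilde g$ is a Lie series in connected
monomials. By $\sigma$-invariance and the hypothesis,
\[\tilde g_0\equiv_n
\Sc\Bigl(\sum_{\delta\in D,\,h\in\Z}L_{B_\delta}(x^{\sigma^h\delta})\Bigr)
=\rho_*\Sc\Bigl(\sum_{\delta,h}L_{B_\delta}(x_{\delta,h})\Bigr).\]
Here $\rho(e_{\delta,h})=\sigma^h\delta$, and the equality is
Lemma~\ref{lem:basic}(3). The map $\rho$ commutes with $\sigma$ and preserves
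the form. It therefore preserves the index. It also sends connected vectors to
connected vectors, because each $\delta$ is connected. So $\rho_*$ commutes
with the trace. Substituting into (\ref{eqn:fold}) sends $x_\delta$ to
$x^{k_\delta\gamma}$ and gives $W_\theta(g)\equiv_nL_B(x^\gamma)$.
\end{proof}

\begin{claim}\label{claim:flow}
Rule {\rm(R4)} is correct if the calls that it makes are.
\end{claim}

\begin{proof}
Work modulo terms of degree greater than $n$ in the $x_i$. Put
$w(t)=W^\gamma_{\vartheta_t}(g)$. By Lemma~\ref{lem:basic}(1), $w$ is constant
near each noncritical $t$. For large $t$, parts (1) and (2) of that lemma show
that $w(t)$ is the part of $\In(g)$ on multiples of $\gamma$. That part is
zero. Hence
\begin{equation}\label{eqn:jumps}
W^\gamma_\theta(g)=\sum_{t\text{ critical}}\bigl(w(t-0)-w(t+0)\bigr).
\end{equation}

Fix a critical $t$, and let $g_0$ be the middle factor at $\vartheta_t$. By
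Lemma~\ref{lem:basic}(1) and (\ref{eqn:kernel}),
$w(t\pm0)=W_{\pm\theta_\gamma}(g_0)$. For $\delta\in D_t$ write
$W^\delta_{\vartheta_t^\delta}(g)=w_\delta(x^\delta)$. Lemmas~\ref{lem:local}
and~\ref{lem:basic}(3) give
\[g_0=\pi_*g',\qquad
g'=\Sc\Bigl(\sum_{\delta\in D_t}w_\delta(x_\delta)\Bigr).\]
Therefore $w(t+0)=w_\gamma(x^\gamma)$ and $w(t-0)=\pi_*W_\zeta(g')$.

The form vanishes on $\ker\zeta$, because $\pi$ maps this kernel into
$\Z\gamma$. So $\Sc=\exp$ on series supported there, and
Lemma~\ref{lem:local} gives
\[W_\zeta(g')\equiv_n\sum_\beta W^\beta_{\zeta^\beta}(g').\]
The only basis vector in $\ker\zeta$ is $e_\gamma$. Its term is
$w_\gamma(x_\gamma)$. Thus
\begin{equation}\label{eqn:onejump}
w(t-0)-w(t+0)=\sum_{\beta\in\Gamma_t}\pi_*W^\beta_{\zeta^\beta}(g').
\end{equation}

It remains to see that order $n-1$ suffices in the calls. Let
$\beta\in\Gamma_t$, and let $\alpha$ be a positive multiple of $\beta$ with
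$|\pi\alpha|\leq n$. The support of $\alpha$ has at least two elements, so
$\alpha_\delta|\delta|\leq n-1$ for every $\delta$. Hence the coefficient of
$x^\alpha$ involves $w_\delta(x^\delta)$ only to order $n-1$. To that order it
is the series of the lace placed at $\delta$.

By (\ref{eqn:kernel}), $\ker\vartheta_t$ has rank at most two. It contains
$\gamma$, whose support has at least three elements. So it contains at most
one basis vector of $\Z^I$. Some $\delta\in\supp\alpha$ therefore has
$|\delta|\geq2$, and $|\alpha|\leq|\pi\alpha|-1\leq n-1$. It follows that the
term of $\beta$ in (\ref{eqn:onejump}) is $L_{B_\beta}(x^{k_\beta\gamma})$.
Summing as in (\ref{eqn:jumps}) gives $L_B(x^\gamma)$.
\end{proof}

Claims~\ref{claim:terminates}, \ref{claim:unfold} and~\ref{claim:flow} complete
the proof of Theorem~\ref{thm:lace}. \qed

\section{Proof of Theorem~\ref{thm:durfee}}\label{sec:durfee}

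Call a series {\bf fermionic to order $n$} if it agrees to order $n$ with
\[\sum_{\eta\in\N^{\mathcal S}}
\frac{v^{R(\eta)}}{\prod_s(q)_{\eta_s}}\;x^{\sum_s\eta_s\bdim s}\]
for some finite set $\mathcal S$, nonzero vectors $\bdim s$, and homogeneous
integral quadratic form $R$. The series $\E(x)$ has this form, with one strand
and $R(\eta)=\eta^2$. Three operations preserve it.
\begin{itemize}
\item A map $\pi_*$ changes only the vectors $\bdim s$.
\item A product takes the disjoint union of the sets $\mathcal S$. It adds the
two forms $R$ and the pairing of the two exponents of $x$.
\item The map $\Phi$ adds $\ind\bigl(\sum_s\eta_s\bdim s\bigr)$ to $R$ and
projects the vectors $\bdim s$.
\end{itemize}
We will express the trace through these operations. Fix a periodic form.

\begin{proposition}\label{prop:period}
Let $a$ be a finite linear combination of connected monomials, and let
$b=\exp a$. Then
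\[\Tr(\cdots\sigma^{-1}b\cdot b\cdot\sigma b\cdots)=\Phi(b).\]
\end{proposition}

\begin{proof}
Each coefficient of the infinite product $P$ involves finitely many factors,
and $P\in\exp\fp$. Replace $b$ by $\exp(\tau a)$ for a scalar variable $\tau$.
Then
\[\frac{dP}{d\tau}P^{-1}=\sum_h\sigma^hc,\qquad
c=\lim_{N\to\infty}(\sigma^{-N}b\cdots\sigma^{-1}b)\,a\,
(\sigma^{-N}b\cdots\sigma^{-1}b)^{-1}.\]
In each degree the limit stabilizes to a finite sum, since distant variables
commute. As $\tr$ is a Lie homomorphism,
$\frac d{d\tau}\Tr P=\Phi(c)\Tr P$.

Put $a_0=a$ and $a_{N+1}=b\,(\sigma a_N)\,b^{-1}$, so that
$\sigma^{-N}a_N\to c$. By Claim~\ref{claim:twisted},
\[\Phi(a_{N+1}b)=\Phi(b\cdot\sigma a_N)=\Phi(a_Nb).\]
Therefore, for every $N$,
\[\frac d{d\tau}\Phi(b)=\Phi(ab)=\Phi(a_Nb)
=\Phi(\sigma^{-N}a_N\cdot\sigma^{-N}b).\]
In a fixed degree and for large $N$, the last expression is $\Phi(c)\Phi(b)$,
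again by Claim~\ref{claim:twisted}. So $\Tr P$ and $\Phi(b)$ satisfy the same
differential equation. Their coefficients are polynomials in $\tau$, and both
equal $1$ at $\tau=0$. Hence they are equal.
\end{proof}

The {\bf mean height} of $\gamma\in\N^{I\times\Z}$ is
$\sum_{i,h}h\gamma_{i,h}/|\gamma|$. Let $\Delta$ be the set of primitive
connected vectors with degree at most $n$ and mean height in $[0,1)$. It is
finite, so its members are supported on a finite set $T\subset I\times\Z$.

Choose $\nu:\Z^T\to\R$ whose values $\nu(e_{i,h})$ are linearly independent
over $\Q$ and close to $h$. Take them so close that $\nu(\beta)/|\beta|$
preserves all strict inequalities between mean heights of vectors in $\N^T$ of
degree at most $n$. For $\delta\in\Delta$, the functional
\[\xi_\delta(\beta)=\frac{\nu(\delta)}{|\delta|}\,|\beta|-\nu(\beta)\]
is generic for $\delta$. Order $\Delta$ by increasing $\nu(\delta)/|\delta|$.

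\begin{claim}\label{claim:window}
For $g\in\exp\fp$,
\[\Tr g\equiv_n\Phi\Bigl(\prod_{\delta\in\Delta}
\exp W^\delta_{\xi_\delta}(g)\Bigr).\]
\end{claim}

\begin{proof}
Working degree by degree, factor $g$ uniquely as an ordered product
$\prod_{u\in\Q}g^{(u)}$. Here $u$ increases from left to right, and
$\log g^{(u)}$ is supported on vectors of mean height $u$. These vectors are
connected. By uniqueness $\sigma g^{(u)}=g^{(u+1)}$. So
$g=\cdots\sigma^{-1}b\cdot b\cdot\sigma b\cdots$ with
$b=\prod_{0\leq u<1}g^{(u)}$. To order $n$ the series $\log b$ has finitely
many terms, and Proposition~\ref{prop:period} gives $\Tr g\equiv_n\Phi(b)$.

Now restrict $g$ to $T$ and factor it by increasing $\nu(\beta)/|\beta|$. To
order $n$, this refines the first factorization. Each new factor is supported
on the multiples of a single primitive $\delta$, and it is the middle factor
at $\xi_\delta$. The factors that make up $b$ are those with
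$\delta\in\Delta$.
\end{proof}

\begin{proposition}\label{prop:fermionic}
For every lace $B$ and every $n$, the series $\exp L_B(x)$ is fermionic to
order $n$.
\end{proposition}

\begin{proof}
Induct on $n$ and then on the depth of $B$. The cases $n=0$ and $B=\bullet$
are clear. Otherwise $\exp L_B(x)$ is obtained by setting $x_i=x^{k_i}$ in
$\Tr g$, where $g=\Sc\bigl(\sum_{i,h}L_{B_i}(x_{i,h})\bigr)$. By
Claim~\ref{claim:window} and Theorem~\ref{thm:lace},
\[\Tr g\equiv_n\Phi\Bigl(\prod_{\delta\in\Delta}
\exp L_{B_\delta}(x^\delta)\Bigr),\qquad
B_\delta=\Lace_n(\delta,\xi_\delta).\]
If $|\delta|=1$, then $B_\delta$ is one of the $B_i$ and has smaller depth. If
$|\delta|\geq2$, then $\exp L_{B_\delta}$ is needed only to order
$\lfloor n/2\rfloor<n$. So every factor is fermionic to order $n$, and the
three operations finish the proof.
\end{proof}

We return to the quiver $Q$. Form the quiver on $I\times\Z$ with an arrow
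$(i,h+1)\to(j,h)$ for each arrow $i\to j$ of $Q$ and each $h$. Let the pairing
of two vertices be the number of arrows from the first to the second, minus
the number in the opposite direction. This form is periodic, with quotient
form $\langle d,e\rangle=\chi(e,d)-\chi(d,e)$. Put
\[g=\Sc\Bigl(\sum_{i,h}\log\E(x_{i,h})\Bigr).\]

\begin{claim}\label{claim:total}
$\displaystyle\Tr g=\sum_{d\in\N^I}
\frac{v^{\chi(d,d)}}{\prod_i(q)_{d_i}}\,x^d$.
\end{claim}

\begin{proof}
All arrows lower $h$. Applying Lemma~\ref{lem:product} on finite ranges of $h$
gives $g=\cdots\sigma^{-1}b\cdot b\cdot\sigma b\cdots$ with
$b=\prod_i\E(x_{i,0})$. The vector $\sum_id_ie_{i,0}$ has index
$-\sum_{i\to j}d_id_j$, so $\Phi(b)$ is the stated series. Now apply
Proposition~\ref{prop:period} to each order.
\end{proof}

For $c\in\R$ put
\[A_c=1+\sum_{\mu(d)=c}v^{\chi(d,d)}P^\mu_d(q)\,x^d.\]
Multiply (\ref{eqn:HN}) by $v^{\chi(d,d)}$. The exponent of $v$ attached to a
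pair $k<l$ becomes
$\chi(d^l,d^k)-\chi(d^k,d^l)=\langle d^k,d^l\rangle$. So
Claim~\ref{claim:total} shows that $\Tr g$ is the product of the $A_c$ in order
of decreasing $c$. Thus $A_c$ is the middle factor of $\Tr g$ at
$d\mapsto\Theta(d)-c|d|$. Let $\tilde\theta$ be the pullback of this
functional to $\Z^{I\times\Z}$, and let $g_0$ be the middle factor of $g$
there. By Proposition~\ref{prop:trace}(2) and Claim~\ref{claim:window},
\[A_c=\Tr g_0\equiv_n\Phi\Bigl(\prod_{\delta\in\Delta,\ \tilde\theta(\delta)=0}
\exp W^\delta_{\xi_\delta}(g_0)\Bigr).\]

Take a small $\varepsilon>0$. If we avoid a countable set of values, each
$\tilde\theta+\varepsilon\xi_\delta$ is generic for $\delta$. By
Lemma~\ref{lem:basic}(1) and Theorem~\ref{thm:lace},
\[W^\delta_{\xi_\delta}(g_0)\equiv_n
W^\delta_{\tilde\theta+\varepsilon\xi_\delta}(g)\equiv_n
L_{B_\delta}(x^\delta),\qquad
B_\delta=\Lace_n(\delta,\tilde\theta+\varepsilon\xi_\delta).\]
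Proposition~\ref{prop:fermionic} now shows that $A_c$ is fermionic to order
$n$, with data $\mathcal S_c$ and $R_c$. All its strands have slope $c$.
Discard those of degree greater than $n$.

For $\eta\in\N^{\mathcal S_c}$ put $\bdim\eta=\sum_s\eta_s\bdim s$ and
\[r_c(\eta)=\tfrac12\bigl(R_c(\eta)-\chi(\bdim\eta,\bdim\eta)\bigr).\]
Comparing coefficients in $A_c$ gives
\begin{equation}\label{eqn:ss}
P^\mu_d(q)=\sum_{\bdim\eta=d}\frac{q^{r_c(\eta)}}{\prod_s(q)_{\eta_s}}
\qquad\text{for }\mu(d)=c,\ |d|\leq n.
\end{equation}
The left side is a power series in $q$, and nothing cancels on the right. So
every exponent $r_c(\eta)$ that occurs is a nonnegative integer. Taking $\eta$
with one or two strands shows that each coefficient of $r_c$ that affects
(\ref{eqn:ss}) is an integer. Set the other coefficients to zero.

Finally, let $\mathcal S=\bigsqcup_c\mathcal S_c$. Write $\eta^c$ for the
restriction of $\eta$ to $\mathcal S_c$, and define
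\[r(\eta)=\sum_cr_c(\eta^c)-\sum_{c>c'}\chi(\bdim\eta^c,\bdim\eta^{c'}).\]
Substituting (\ref{eqn:ss}) into (\ref{eqn:HN}) gives (\ref{eqn:main}). The
last assertion of Theorem~\ref{thm:durfee} is (\ref{eqn:ss}) itself. \qed

\end{document}
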